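# Instability of converging shocks: the Guderley solution without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Guderley's converging shock is linearly and nonlinearly unstable under non-radial perturbations, modulo its symmetries, in dimensions two and three and for every adiabatic exponent $1<\gamma\le5/3$. In dimension three this is the range in which it is known to be stable among radial flows. The instability is read from signs at the sonic point, with no numerical integration. For $\gamma$ near $1$ we also show that any prescribed number of spherical harmonics is unstable.

## Introduction

We study the Euler equations of an ideal gas in dimension $d\in\{2,3\}$,
$$
\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad \rho(\partial_t+\mathbf u\cdot\nabla)\mathbf u+\nabla\mathsf p=0,\qquad(\partial_t+\mathbf u\cdot\nabla)(\mathsf p\rho^{-\gamma})=0,
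$$
near the self-similar solution of Guderley [Gu]. In that solution a spherical shock of radius proportional to $(-t)^{1/\lambda}$, $\lambda>1$, runs into cold gas at rest and focuses with unbounded strength.

Its existence was proved by Jang, Liu and Schrecker [JLS], and Cialdea, Shkoller and Vicol [CSV] showed that it can arise from shock-free data. The study of radial perturbations goes back to Morawetz [Mo]. Recently Cialdea [C] proved nonlinear radial stability for $d=3$ and $1<\gamma\le5/3$.

Without symmetry, instability has been expected since Butler [Bu]. In the Chester–Chisnell–Whitham approximation [W, GBB], a harmonic of degree $l$ on the front grows, relative to the radius, like $(\text{radius})^{-\sigma}$, where
$$
\sigma^2-\lambda\sigma+(\lambda-1)\frac{l(l+d-2)}{d-1}=0 .
$$
Numerical studies of the exact linearized equations also find unstable modes [Br, MSI]. To our knowledge no proof was available, even at the linear level. The non-radial analysis of [ChSV] and the instability result of [CRS] concern shock-free implosions.

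The purpose of this paper is to prove that

- for $1<\gamma\le 5/3$ the linearized problem has a growing solution of degree one that is not a translation (Theorem 2.5);
- for each $L$, all degrees $1\le l\le L$ are unstable when $\gamma$ is close enough to $1$ (Theorem 2.6);
- these modes are realized by exact smooth solutions, so that Guderley's shock is nonlinearly unstable for $1<\gamma\le5/3$ (Theorem 3.3).

Instability is measured by the ratio between the largest and the smallest pressure on the front. No translation, change of scale or change of clock can remove it. In particular the symmetry assumption in [C] cannot be dropped.

The guiding idea comes from the work of Duchêne and Rodrigues on scalar balance laws [DR]. There, spectral problems are solved by integrating away from a characteristic point, the shock position is one of the unknowns, and stability is decided by a few signs. Here the characteristic point is the sonic point behind the shock. We issue a solution from the shock and record the sign with which it blows up at the sonic point. The sign is the same for $\sigma=0$ and for large $\sigma$, so the number of positive eigenvalues is even. In degree one, translations provide the eigenvalue $\sigma=1$, hence there is another. Such parity counts are classical [PW, GZ], and determinants involving a sonic point were used for roll waves in [JNRYZ].

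Three obstacles have to be overcome.

- The profile is not explicit. We derive the inequalities we need from two monotone quantities.
- The spectral problem is a singular system of four equations. At $\sigma=0$ we find variables in which it becomes a cooperative system.
- A shock entering cold gas just fails Majda's uniform stability condition [Ma], so the usual nonlinear theory does not apply. We sum a series of approximate solutions, of the kind used in [Gr], in a space of functions holomorphic around the sonic point, where no derivative is lost.

We do not treat $\gamma>5/3$. We also leave open the instability of the degrees $l\ge2$ when $\gamma$ is not close to $1$.

Section 1 describes profiles and defines instability. Section 2 proves the spectral results and Section 3 the nonlinear one.

## 1. Preliminaries on converging shocks

Throughout, $1<\gamma\le5/3$ and
$$
k=d-1,\quad \delta=\frac{\gamma-1}2,\quad g=\frac2\gamma,\quad \lambda=1+\nu,\quad U_0=\frac{\gamma-1}{\gamma+1},\quad V_0=1-U_0 .
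$$
Ahead of the shock $(\rho,\mathbf u,\mathsf p)=(1,0,0)$. Write $t=-e^{-\lambda\tau}/\lambda$ and use polar coordinates $(r,\omega)$, $\omega\in\mathbb S^k$. Let the front be $r=e^{\psi(\tau,\omega)-\tau}$. Behind it set
$$
r=e^{y+\psi-\tau},\quad \mathbf u=re^{\lambda\tau}(-V\omega+T),\quad \mathsf p=e^{\gamma P+2\psi+2\nu\tau},\quad\rho=e^{P-S},\quad U=1-V,\tag{1.1}
$$
with $T$ tangent to the sphere. From now on $\nabla$ and $\operatorname{div}$ act on $\mathbb S^k$. With
$$
C^2=\gamma e^{2\delta P+S-2y},\qquad q=1-\nu-2U,\qquad \mathcal D=\partial_\tau+(U-\psi_\tau-T\cdot\nabla\psi)\partial_y+T\cdot\nabla,
$$
the Euler equations for $W=(P,U,S,T)$ read
$$
\begin{aligned}
\mathcal DP+\partial_yU+\operatorname{div}T-\nabla\psi\cdot\partial_yT&=dV-g(\nu+\psi_\tau+T\cdot\nabla\psi),\\
\mathcal DU+C^2\partial_yP&=V(\nu+U)+|T|^2,\\
\mathcal DS&=-g(\nu+\psi_\tau+T\cdot\nabla\psi),\\
\mathcal DT+C^2\big(\nabla P+(g-\partial_yP)\nabla\psi\big)&=qT .
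\end{aligned}\tag{1.2}
$$
The Rankine–Hugoniot conditions at $y=0$ are
$$
V=V_0\frac{1-\psi_\tau}{1+|\nabla\psi|^2},\qquad T=V\nabla\psi,\qquad P-P_0=S-S_0=g\ln\frac{1-\psi_\tau}{\sqrt{1+|\nabla\psi|^2}},\tag{1.3}
$$
where $e^{\gamma P_0}=V_0$ and $e^{P_0-S_0}=1/U_0$.

### 1.1 Structure of profiles

For steady radial solutions, with $\psi=0$, $T=0$ and $Y=P'$, System (1.2) becomes
$$
U'+UY=dV-g\nu,\qquad UU'+C^2Y=V(\nu+U),\qquad US'=-g\nu .\tag{1.4}
$$
At the shock $U=U_0$ and $C^2=C_0^2:=\gamma U_0V_0=\delta(1-U_0^2)$. The last equation forces $U>0$. With $\Delta=C^2-U^2$ we have
$$
\Delta\,Y=h(U):=\nu(V+gU)-kUV,\qquad \frac{C'}C=\delta Y-1-\frac{g\nu}{2U}.\tag{1.5}
$$

**Definition 1.1.** A *Guderley profile* is a real-analytic solution $\underline W$ of (1.3)–(1.4) on an interval $[0,y_1]$, for some $\nu>0$, such that $C-U$ vanishes at exactly one point $y_\star$, and $0<y_\star<y_1$.

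It is proved in [JLS] that for $d\in\{2,3\}$ and $1<\gamma\le3$ there are $\nu>0$ and a solution, real-analytic behind the shock, with $V,C\to0$ as $y\to\infty$. Stopping it shortly after the first zero of $C-U$ gives a Guderley profile. This is all we use from [JLS]. We fix any Guderley profile and write $U_\star=U(y_\star)$.

**Proposition 1.2.** *On $[0,y_\star]$ one has*
$$
U\le U_\star<\tfrac12,\qquad C^2\le\delta(1-U^2),\qquad V^2>gC^2,\qquad Y>0 .
$$
*Moreover $h(U)=k(U_\star-U)(U_+-U)$ with $U_\star<U_+<1$, and at $y_\star$*
$$
C'<0<U',\qquad \sigma_\star:=-\tfrac12\big(h'(U)+(\gamma+1)UY\big)>0 .
$$

*Proof.* We work on $[0,y_\star]$, where $C\ge U$. By (1.4)–(1.5), the functions $H=C^2+\delta U^2$ and $\Gamma=C^2U^{2\delta}$ satisfy
$$
H'=2(\delta UV-C^2)+\frac{g\nu}U(\gamma\delta UV-C^2),\qquad \frac{\Gamma'}\Gamma=-\frac{2j}U,\qquad j:=U+\nu-\delta dV .
$$

*Step 1.* Wherever $H=\delta$ we have $C^2\ge\delta/(1+\delta)\ge3\delta/4$. Since $UV\le1/4$, this gives $H'<0$. As $H(0)=\delta$, we get $H<\delta$ for $y>0$. Hence $C^2\le\delta(1-U^2)$ and $U^2<U_0\le1/4$.

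*Step 2.* From $h(U_\star)=0$ we get $\nu=kN(U_\star)$, where $N(U)=UV/(V+gU)$. The function $N$ increases on $[0,U_m]$ and decreases on $[U_m,1]$, with $U_m=1/(1+\sqrt g)$. Thus $h$ has roots $U_-\le U_m\le U_+$ in $(0,1)$. If $y<y_\star$ and $U\in[U_-,U_+]$, then $Y\le0$ and
$$
UU'=V(\nu+U)-C^2Y>0 .
$$
Consequently, if $U_\star<U_m$, then $U_\star=U_-$ and $U<U_\star$ on $[0,y_\star)$.

*Step 3.* Suppose that $gC^2\ge V^2$ at some point $y_2$. Step 1 gives $1/2>U(y_2)\ge1/(2\gamma-1)\ge3/7$. Hence $\gamma>3/2$, $g<4/3$ and $U_m>3/7$. By Step 2, $U_\star\in[3/7,1/2]$, so
$$
\nu\ge k\min\{N(3/7),N(1/2)\}\ge 3k/14 .
$$
If $U>2/7$, then $j>\frac27+\frac{3k}{14}-\frac{5d}{21}=\frac{2-k}{42}\ge0$ and $\Gamma$ decreases. If $U\le2/7$, as is the case at $y=0$, Step 1 gives
$$
\Gamma\le\delta(1-U^2)U^{2\delta}\le\tfrac{45}{49}\,\delta\,(2/7)^{2\delta}.
$$
This last bound therefore holds everywhere. On the other hand $C\ge\max\{U,V/\sqrt g\}$ at $y_2$, and $V^2U^{2\delta}$ decreases for $U\ge U_0$. So $\Gamma(y_2)\ge U_m^{2+2\delta}$, whence
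$$
\delta^{-1}U_m^2(7U_m/2)^{2\delta}\le 45/49<0.92 .
$$
The left side increases with $U_m$ and decreases with $\delta$. For $3/2<\gamma\le8/5$ we have $U_m>0.464$ and $\delta\le0.3$, so it exceeds $0.95$. For $8/5\le\gamma\le5/3$ we have $U_m>0.472$ and $\delta\le1/3$, so it exceeds $0.93$. This is a contradiction.

Thus $V^2>gC^2$. At $y_\star$ this means $U_\star<U_m$. By Step 2, $U<U_\star$ and $Y>0$ on $[0,y_\star)$.

*Step 4.* Suppose that $j(y_\star)\le0$. Then $j\le0$ throughout, $\Gamma$ is nondecreasing, and $U_\star^{1+\delta}\ge C_0U_0^\delta$. At $y_\star$ we have $j\ge dV\big(\frac{U}{V+gU}-\delta\big)$, so $U_\star\le\gamma\delta(1-U_\star)\le\gamma U_0$. It follows that $\gamma^{1+\delta}\ge C_0/U_0\ge\sqrt5$, whereas $\gamma^{1+\delta}\le(5/3)^{4/3}<2$. Hence $j(y_\star)>0$.

At $y_\star$ we have $U'\ge0$ and $C'+\delta U'=-j$, so $C'<0$. Differentiating (1.5) gives $2U(C'-U')Y=h'(U)U'$. If $U'$ vanished, so would $Y$, contradicting the second equation in (1.4). Thus $U'>0$, $Y>0$ and $\sigma_\star=UYj/U'>0$. ∎

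In particular $C-U$ has a simple zero at $y_\star$, and $C<U$ on $(y_\star,y_1]$. Sound waves move away from the sonic point on both sides, as at the stable characteristic points of [DR].

### 1.2 Notions of stability

#### 1.2.1 Nonlinear stability

A *perturbed shock* is a smooth solution $(W,\psi)$ of (1.2)–(1.3) for $0\le y\le y_1$. Near the profile it defines, through (1.1), an entropy solution of the Euler equations with one compressive shock. All characteristics leave through $y=y_1$, so no data are prescribed there.

Let $\mathcal Q(\tau)$ be the ratio of the maximum to the minimum of $\mathsf p$ just behind the front. It equals $1$ for every radial flow, whatever its center. By (1.1) and (1.3), on the front
$$
\ln\mathsf p=\ln V_0+2\nu\tau+2(\psi-\psi_\tau)+O(|\psi_\tau|^2+|\nabla\psi|^2).\tag{1.6}
$$

**Definition 1.3.** The profile is *nonlinearly unstable* if there is $\mathcal Q_0>1$ with the following property. For all $m\in\mathbb N$ and $\varepsilon>0$, some perturbed shock on an interval $[0,\tau_\varepsilon]$ satisfies
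$$
\|(W-\underline W,\psi)(0)\|_{C^m}\le\varepsilon,\qquad \mathcal Q(\tau_\varepsilon)\ge\mathcal Q_0 .
$$

#### 1.2.2 Spectral stability

Let $\vartheta$ be the angle to a fixed axis. Let $Z_l$ be $\cos l\vartheta$ if $d=2$, and the Legendre polynomial of degree $l$ in $\cos\vartheta$ if $d=3$. Put $a=a_l=\sqrt{l(l+k-1)}$, so that $\operatorname{div}\nabla Z_l=-a^2Z_l$. From here on $U,V,S,C,Y,q$ refer to the profile. Set
$$
\Phi_0=(g-Y,\,-U',\,g-S',\,0).
$$
We linearize (1.2)–(1.3) and use the usual good unknown $W-\underline W+\psi\Phi_0$. We seek it in the form $e^{\sigma\tau}(pZ_l,uZ_l,sZ_l,v\nabla Z_l/a)$, with $\psi=\alpha e^{\sigma\tau}Z_l$ and with $v=0$ when $l=0$. Then $\Phi=(p,u,s,v)$ solves
$$
\begin{aligned}
(\sigma+U\partial_y)p+u'+(Y+d)u-av&=0,\\
(\sigma+U\partial_y)u+C^2p'+(U'-q)u+C^2Y(2\delta p+s)&=0,\\
(\sigma+U\partial_y)s-g\nu u/U&=0,\\
(\sigma+U\partial_y)v+aC^2p-qv&=0,
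\end{aligned}\tag{1.7}
$$
$$
\Phi(0)=\alpha\,b(\sigma),\qquad b(\sigma):=\Phi_0(0)+(-g\sigma,\,V_0\sigma,\,-g\sigma,\,aV_0).\tag{1.8}
$$
We call $\sigma$ an *eigenvalue of degree $l$* if (1.7)–(1.8) has a solution that is analytic on $[0,y_1]$ and has $\alpha=1$.

We need two solutions given by symmetries. Both can be checked by differentiating (1.4). Scaling shows that $\Phi_0$ solves the first three equations of (1.7) when $\sigma=0$. Translation shows that $\sigma=1$ is an eigenvalue of degree one, with
$$
\Phi=e^{-y}(-Y,\,V-U',\,-S',\,aV).\tag{1.9}
$$

## 2. Instability mechanisms

### 2.1 Selection at the sonic point

Introduce $\phi=u-Cp$, $\phi_+=u+Cp$ and $\chi=(\phi_+,s,v)$. The first two equations of (1.7) become
$$
\begin{aligned}
(C-U)\phi'&=\sigma\phi-\big(h'(U)+(C+U)Y+d(C-U)\big)u+C^2Y(2\delta p+s)-(C-U)C'p+aCv,\\
(C+U)\phi_+'&=-\sigma\phi_++\big(q-U'-C(Y+d)\big)u-C^2Y(2\delta p+s)+(C+U)C'p+aCv .
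\end{aligned}\tag{2.1}
$$
Only the equation for $\phi$ is singular. In the variables $(\phi,\chi)$, the coefficient of $\phi$ on its right side equals $\sigma+\sigma_\star$ at $y_\star$.

Let $\mathcal O=\{y\in\mathbb C:0<\operatorname{Re}y<y_1,\ |\operatorname{Im}y|<\epsilon_0\operatorname{Re}y\}$. We take $\epsilon_0$ so small that the profile is holomorphic near $\overline{\mathcal O}$, that $U$, $C$ and $C+U$ do not vanish there, and that $C-U$ vanishes only at $y_\star$. Let $\mathcal H$ be the space of functions continuous on $\overline{\mathcal O}$ and holomorphic in $\mathcal O$, with the supremum norm $\|\cdot\|$.

**Lemma 2.1.** *Let $\operatorname{Re}\sigma>-\sigma_\star$, $F\in\mathcal H^4$ and $\chi_\star\in\mathbb C^3$. System (1.7) with right side $F$ has exactly one solution $\Phi\in\mathcal H^4$ with $\chi(y_\star)=\chi_\star$. The map $(F,\chi_\star)\mapsto(\Phi,\Phi')\in\mathcal H^8$ is bounded and depends holomorphically on $\sigma$.*

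*Proof.* With $\varrho=(\sigma+\sigma_\star)/(U'-C')(y_\star)$, the system has the form
$$
(y-y_\star)\phi'+\varrho\phi=R:=(y-y_\star)A_1\phi+A_2\chi+F_1,\qquad\chi'=A_3\phi+A_4\chi+F_2,
$$
with holomorphic coefficients. Since $\operatorname{Re}\varrho>0$, it is equivalent in $\mathcal H^4$ to
$$
\phi(y)=\int_0^1\theta^{\varrho-1}R\big(y_\star+\theta(y-y_\star)\big)\,d\theta,\qquad\chi(y)=\chi_\star+\int_{y_\star}^y(A_3\phi+A_4\chi+F_2).
$$
For $M$ large and then $L$ large, this is a contraction in the norm $\sup e^{-L|y-y_\star|}\max\{|\phi|,M|\chi|\}$, locally uniformly in $\sigma$. The equation bounds $\Phi'$ on $\partial\mathcal O$, and the maximum principle bounds it inside. ∎

Let $E_1,E_2,E_3$ be the solutions with $F=0$ and with $\chi_\star$ running through the standard basis. In the coordinates $(\phi,\chi)$ define
$$
D_l(\sigma)=\det\big(b(\sigma),E_1(0),E_2(0),E_3(0)\big).
$$
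This function is holomorphic for $\operatorname{Re}\sigma>-\sigma_\star$ and real for real $\sigma$. The vectors $E_i(0)$ are independent, so the zeros of $D_l$ are the eigenvalues of degree $l$.

For $\sigma\ge0$ we call *shock solution* the solution of (1.7) on $[0,y_\star)$ with $\Phi(0)=b(\sigma)$.

**Lemma 2.2.** *If the shock solution satisfies $\phi(y)\to\pm\infty$ as $y\uparrow y_\star$, then $\pm D_l(\sigma)>0$.*

*Proof.* Grönwall's lemma gives $|\ch(y)|\lesssim1+\int_0^y|\phi|$ for the regular components $\chi(y)$. Choose $y_n\uparrow y_\star$ with $|\phi(y_n)|=\max_{[0,y_n]}|\phi|$. Then $\chi(y_n)=o(|\phi(y_n)|)$, so
$$
\det(\Phi,E_1,E_2,E_3)(y_n)=\phi(y_n)(1+o(1)).
$$
This Wronskian has constant sign on $[0,y_\star)$. ∎

### 2.2 Signs at the two ends of the positive axis

**Proposition 2.3.** *For each $l\ge0$, $D_l(\sigma)>0$ when $\sigma$ is large.*

*Proof.* The parameter $\sigma$ enters the equation for $\chi$ through the dissipative term $-\sigma\operatorname{diag}\big(\frac1{C+U},\frac1U,\frac1U\big)\chi$. So, with $K$ independent of $\sigma\ge0$,
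$$
(C-U)\phi'\ge\sigma\phi-K(|\phi|+|\chi|),\qquad|\chi|'\le K(|\phi|+|\chi|).
$$
By (1.8), $\phi(0)=\sigma(V_0+gC_0)+O(1)$, and $|\chi(0)|<L\phi(0)$ with $L$ independent of large $\sigma$. For $\sigma$ large the cone $|\chi|\le L\phi$ is invariant, and inside it $(C-U)\phi'\ge\phi$. Thus $\phi\to+\infty$, and Lemma 2.2 applies. ∎

**Proposition 2.4.** *For each $l\ge1$, $D_l(0)>0$.*

*Proof.* Let $\sigma=0$ and write the shock solution as $\Phi_0+(p,u,s,a(V+w))$. The new $p,u,s,w$ vanish at $y=0$, and $(p,u,s,a(V+w))$ solves the first three equations of (1.7). Set
$$
\kappa=1+(g-1)\nu,\qquad f=V^2-gC^2,\qquad A=C^2p+Uu .
$$
Note that $\kappa-q=2U+g\nu$. By (1.4)–(1.5), the second and fourth equations of (1.7) become
$$
UA'=(q-\kappa)A+\kappa Uu-UC^2Ys,\qquad Uw'=qw-A+Uu+f .
$$
We replace $A$ by the two combinations
$$
B=A+\frac{C^2s}{2\delta},\qquad\Theta=\kappa w-A .
$$
We then eliminate $p'$ between the first two equations of (1.7), using $C^2(2\delta p+s)=2\delta(B-Uu)$. With $m=\Delta(Y+d)+U\big(h'(U)+(\gamma+1)UY\big)$, the result is
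$$
\begin{aligned}
\Delta u'&=-mu+2\delta UYB+a^2C^2w+a^2C^2V,\\
UB'&=(q-\kappa)B+\Big(\kappa U+\frac{g\nu C^2}{2\delta U}\Big)u,\\
Us'&=g\nu u/U,\\
U\Theta'&=q\Theta+UC^2Ys+\kappa f,\\
Uw'&=(q-\kappa)w+\Theta+Uu+f .
\end{aligned}\tag{2.2}
$$
By Proposition 1.2, $Y$ and $f$ are positive, and $\kappa>0$ because $g>1$. So every off-diagonal coefficient and every source term in (2.2) is nonnegative. The five unknowns vanish at $y=0$, hence they are nonnegative on $[0,y_\star)$.

Since $m(y_\star)=-2U_\star\sigma_\star<0$, we have $\Delta u'\ge a^2C^2V$ near $y_\star$. Therefore $u$ is eventually increasing and tends to $+\infty$. Then $B$ and $s$ are $O(\int_0^yu)=o(u)$, so $Cp=-(1+o(1))u$. Thus $\phi=(2+o(1))u\to+\infty$, and Lemma 2.2 applies. ∎

### 2.3 Instability of the shock position

**Theorem 2.5.** *Let $d\in\{2,3\}$ and $1<\gamma\le5/3$. The linearization about any Guderley profile has a real solution, analytic on $[0,y_1]$, whose front is*
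$$
\psi=e^{\sigma_1\tau}Z_1\quad\text{for some }\sigma_1\in(0,\infty)\setminus\{1\},\qquad\text{or}\qquad\psi=\tau e^{\tau}Z_1 .
$$
*In both cases $\psi-\psi_\tau$, which governs the pressure on the front, is nonconstant in $\omega$ and grows exponentially.*

*Proof.* The function $D_1$ is positive at $0$ and near $+\infty$, and $D_1(1)=0$ by (1.9). If it has another positive zero, we are in the first case.

Otherwise $\sigma=1$ is a zero of order at least two. Complete the vectors $E_i(0)$ to a basis by a constant vector, and expand $b(\sigma)$ in this basis. We obtain solutions $\Phi^\sigma$ of (1.7), analytic in $(y,\sigma)$, with $\Phi^\sigma(0)=b(\sigma)+O((\sigma-1)^2)$. Differentiating $e^{\sigma\tau}(\Phi^\sigma,1)$ with respect to $\sigma$ at $\sigma=1$ gives the second case.

Finally, $\psi-\psi_\tau$ equals $(1-\sigma_1)e^{\sigma_1\tau}Z_1$ or $-e^\tau Z_1$. ∎

To first order the front remains a sphere in this mode. Its center moves, and one pole becomes stronger than the other.

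### 2.4 Specialization to $\gamma$ near one

**Theorem 2.6.** *For every $L$ there is $\gamma_L>1$ such that, if $1<\gamma<\gamma_L$, each degree $1\le l\le L$ has an eigenvalue in $(0,1/2)$ and another in $(1/2,\infty)$.*

*Proof.* By Propositions 2.3 and 2.4, it suffices to show that $D_l(1/2)<0$. Put $\varepsilon=\sqrt\delta$. All estimates below are uniform on $[0,y_\star)$ as $\varepsilon\to0$, with $l$ fixed.

*The profile.* By Proposition 1.2, $U_0\le U_\star\le\varepsilon$. Hence $\nu=kU_\star(1+o(1))$ and $U_+=\nu/(kU_\star)\to1$.

On any interval $[y,y_\star]$ where $C\ge U_\star$, (1.5) gives $Y\le k/(U_\star+U)$, and therefore
$$
\frac{C'}C\le k(1+\delta)-1-\frac{g\nu}{2U_\star}<0 .
$$
Since $C'(y_\star)<0$, these bounds hold on all of $[0,y_\star]$. So $UY\le k/2$ and $4/3\le U'\le3$. With $x=\int_0^ydy/U$, it follows that
$$
y_\star\le\varepsilon,\qquad e^{4x/3}\le U/U_0\le e^{3x},\qquad e^x\lesssim\varepsilon^{-3/4},\qquad|C'|/C\lesssim\varepsilon/U .
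$$
Thus $\ln(C_0/C)\lesssim\varepsilon x\to0$. This shows that $C\sim\varepsilon$ and $U_\star\sim\varepsilon$, and that $x(y_\star)\to\infty$. Moreover
$$
0\le C-U_\star\lesssim\varepsilon^2\ln(U_\star/U)=o(U_\star-U).
$$
Therefore $(C+U)Y=h/(C-U)=k+o(1)$, while $h'(U)=-k+o(1)$. The coefficient of $u$ in the first line of (2.1) is thus $o(1)$.

*The shock solution for $\sigma=1/2$.* By (1.8), $\phi(0)=-1/2+o(1)$, and $\phi_+$, $\varepsilon s$ and $v$ are $O(1)$ at $y=0$. Let $\mu(y)=\max_{[0,y]}(|\phi|+|\phi_+|)$. Integrate the last two equations of (1.7) in the variable $x$, using $\varepsilon^2/U\lesssim e^{-4x/3}$ and $q\le1$. We get
$$
\varepsilon|s|\lesssim e^{-x/2}\mu,\qquad C|v|\lesssim\varepsilon^{5/8}\mu .
$$
The second line of (2.1) now gives $\varepsilon|\phi_+'|\lesssim\mu$. Since $y_\star\le\varepsilon$, Grönwall's lemma yields $\mu(y)\lesssim\max_{[0,y]}|\phi|$. The first line of (2.1) becomes
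$$
(C-U)\phi'=\tfrac12\phi+\big(O(e^{-x/2})+o(1)\big)\max_{[0,y]}|\phi| .
$$
Fix $x_0$, independent of $\varepsilon$, such that the bracket is at most $1/4$ in modulus for $x\ge x_0$ and small $\varepsilon$. On $\{x\le x_0\}$ we have $y=O(\varepsilon^2)$ and $C-U\sim\varepsilon$, so $\phi=-1/2+o(1)$ there. Beyond $x_0$, the inequality $-\phi\ge\frac34\max_{[0,y]}|\phi|$ persists, because it implies $(C-U)\phi'\le\phi/6$. Hence $\phi\to-\infty$, and Lemma 2.2 concludes the proof. ∎

## 3. Nonlinear instability

### 3.1 Linear estimates

Consider (1.7) with right side $F\in\mathcal H^4$, and the boundary condition $\Phi(0)=\alpha b(\sigma)+G$. By Lemma 2.1 and Cramer's rule, it has a unique solution $(\Phi,\alpha)=\mathcal R_l(\sigma)(F,G)$ whenever $D_l(\sigma)\ne0$. By Proposition 2.3, $\mathcal R_l$ is meromorphic in $\operatorname{Re}\sigma>0$.

The next estimate gains a full derivative in every direction. This is possible because the sonic point is interior to $\mathcal O$.

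**Lemma 3.1.** *Let $\beta>0$. If $\mathcal O$ is thin enough, there are $\sigma_2$ and $K$ such that, for real $\sigma\ge\sigma_2$ and $a_l\le\beta\sigma$, we have $D_l(\sigma)\neq0$ and*
$$
\sigma\|\Phi\|+\|\Phi'\|+\sigma^2|\alpha|\le K(\|F\|+\sigma|G|).\tag{3.1}
$$

*Proof.* Let $\eta=a/\sigma\in[0,\beta]$. Away from $y_\star$, the system reads
$$
\Phi'=\sigma\mathbf K(y,\eta)\Phi+O(|\Phi|+|F|).
$$
The eigenvalues of $\mathbf K$ are $-1/U$, twice, and $(U\pm C\zeta)/\Delta$, where $\zeta^2=1+\Delta\eta^2$.

For real $y<y_\star$, one eigenvalue is positive and three are negative. For real $y>y_\star$, all have negative real part. For complex $y$ near $y_\star$, we take $\zeta$ near $1$. Then $(U-C\zeta)/\Delta=-(1+C^2\eta^2)/(U+C\zeta)$ has negative real part, and $(y_\star-y)(U+C\zeta)/\Delta$ has positive real part. By compactness, if $\epsilon_0$ is small, each eigenvalue $\xi$ at each $y\in\overline{\mathcal O}\setminus\{y_\star\}$ satisfies
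$$
\operatorname{Re}(\xi z)<0\ \text{ for all }z\in\overline{\mathcal O}\setminus\{0\},\qquad\text{or}\qquad\operatorname{Re}\big(\xi(y_\star-y)\big)>0 .\tag{3.2}
$$

It suffices to bound $\sigma\|\Phi\|$. Indeed the boundary condition then bounds $\alpha$, and the equation on $\partial\mathcal O$ bounds $\Phi'$. The estimate with $F=G=0$ also excludes zeros of $D_l$.

Suppose that the bound fails. Then there are solutions with $\sigma_n\to\infty$, $\|\Phi_n\|=1$ and $\|F_n\|/\sigma_n+|G_n|\to0$. By the maximum principle, $|\Phi_n(y_n)|=1$ at some $y_n\in\partial\mathcal O$. After extraction, $y_n\to y_\infty\ne y_\star$ and $\eta_n\to\eta$, and one of the following cases occurs.

*Case 1: $\sigma_n|y_n|\to\infty$.* Rescale $\Phi_n(y_n+z/\sigma_n)$ along the segments from $y_n$ to $0$ and from $y_n$ to $y_\star$. In the limit we get a function $e^{z\mathbf K(y_\infty,\eta)}\Phi_\infty$, with $|\Phi_\infty|=1$, that is bounded on both limiting rays. By (3.2), every nonzero spectral component grows exponentially on one of these rays. This is a contradiction.

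*Case 2: $\sigma_ny_n$ is bounded.* Then $\Phi_n(z/\sigma_n)$ converges to a nonzero function $e^{z\mathbf K(0,\eta)}\Phi_\infty$ that is bounded for $z>0$. The boundary condition gives $\Phi_\infty=\alpha_\infty(-g,V_0,-g,\eta V_0)$. Boundedness means that $\Phi_\infty$ is annihilated by the left eigenvector of the positive eigenvalue, namely
$$
(p,u,s,v)\mapsto u-C_0\zeta p+U_0\eta v .
$$
Since $\Delta(0)=U_0$, this condition reads $\alpha_\infty\,\zeta\,(V_0\zeta+gC_0)=0$, with $\zeta\ge1$. So $\alpha_\infty=0$, again a contradiction. ∎

The factor $\zeta$ in the last determinant vanishes at some imaginary frequencies. This is the failure of Majda's condition mentioned in the introduction. Our construction uses Lemma 3.1 only for real $\sigma$.

### 3.2 Unstable solutions

**Proposition 3.2.** *Let $X_1$ be a real solution of the linearization of (1.2)–(1.3), analytic in $y$, of degree $l_0\ge1$. Assume that it has the form $e^{\sigma_1\tau}$ times a polynomial of degree at most one in $\tau$, with $\sigma_1>0$. Then there is a perturbed shock on some interval $(-\infty,\tau_0]$ such that, in every $C^m$ norm,*
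$$
(W-\underline W,\psi)=X_1+O(e^{3\sigma_1\tau/2})\qquad\text{as }\tau\to-\infty .
$$

*Proof.* We construct a convergent series $(W-\underline W,\psi)=\sum_{n\ge1}X_n$, with $X_n=(W_n,\psi_n)$.

Apply Lemma 3.1 with $\beta=2l_0/\sigma_1$, so that $a_l\le\beta n\sigma_1$ whenever $l\le nl_0$. We also take $\mathcal O$ thin enough for $X_1$ to be holomorphic near $\overline{\mathcal O}$. Choose $n_0$ with $n_0\sigma_1\ge\sigma_2$. Let $J\ge1$ bound the orders of the poles of $\mathcal R_l$ at $n\sigma_1$, for the finitely many pairs with $n<n_0$ and $l\le nl_0$.

*Step 1: norms.* A *term of order $n$* is a sum
$$
f=e^{n\sigma_1\tau}\sum_{i\le2Jn}\ \sum_{l\le nl_0}\tau^if_{il}(y)Z_l,\qquad f_{il}\in\mathcal H .
$$
For tangent fields we replace $Z_l$ by $\nabla Z_l/a_l$, $l\ge1$. We set $\|f\|_1=\sum R^i\|f_{il}\|$, with $R\ge1$ to be chosen.

Recall that $Z_lZ_m=\sum_jc_{lmj}Z_j$ with $c_{lmj}\ge0$, $\sum_jc_{lmj}=1$ and $|l-m|\le j\le l+m$. This is elementary for $d=2$; see [A, Lecture 5] for $d=3$. It follows that
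$$
\nabla Z_l\cdot\nabla Z_m=\sum_jc_{lmj}\frac{a_l^2+a_m^2-a_j^2}2Z_j,\qquad Z_m\nabla Z_l=\sum_{j\ge1}c_{lmj}\frac{a_l^2+a_j^2-a_m^2}{2a_j^2}\nabla Z_j .
$$
In the second identity, both sides are gradients and they have the same divergence. For such triples $|a_l^2+a_m^2-a_j^2|\le4a_la_m$, and likewise after permuting the indices.

Hence the product of terms of orders $n$ and $n'$, scalar or vector, has order $n+n'$ and norm at most twice the product of their norms. On terms of order $n$, the operators $\partial_\tau$, $\nabla$ and $\operatorname{div}$ have norm $O(n)$. Our tangent fields are gradients, so $T\cdot\nabla T=\frac12\nabla|T|^2$. We define
$$
M_n=n\|W_n\|_1+\|\partial_yW_n\|_1+n^2\|\psi_n\|_1 .
$$

*Step 2: the recursion.* Insert the series in (1.2)–(1.3). At order $n\ge2$, the pair $(W_n+\psi_n\Phi_0,\psi_n)$ must solve (1.7)–(1.8) with $\partial_\tau$ in place of $\sigma$. The sources $F_n$ and $G_n$ are sums of products of at least two earlier terms.

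We claim that there is a real solution, of degree at most $J(2n-1)$ in $\tau$, such that
$$
M_n\le K(\|F_n\|_1+n\|G_n\|_1),\tag{3.3}
$$
with $K$ independent of $n$. By induction, the sources have degree at most $J(2n-2)$ in $\tau$.

For $n\ge n_0$, write $\partial_\tau=n\sigma_1+\mathcal N$, where $\mathcal N$ differentiates the polynomial in $\tau$. This operator is nilpotent and has norm at most $2Jn/R$. We solve by descending induction on the power of $\tau$, which does not raise the degree. Sum (3.1) over $i$ and $l$. The terms containing $\mathcal N$ contribute $O(J/R)$ times the left side, and they are absorbed once $R$ is fixed large enough. This proves (3.3).

For $n<n_0$, a source $\tau^ie^{n\sigma_1\tau}(F,G)$ of degree $l$ is matched by the solution
$$
\operatorname*{Res}_{\sigma=n\sigma_1}\ \frac{i!\,e^{\sigma\tau}}{(\sigma-n\sigma_1)^{i+1}}\,\mathcal R_l(\sigma)(F,G).
$$
This raises the degree in $\tau$ by at most $J$. Only finitely many bounded operators are involved, so (3.3) holds again.

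*Step 3: convergence.* The nonlinear terms of (1.2) are analytic in $W-\underline W$, $\psi_\tau$ and $\nabla\psi$, and contain at most one derivative of $W$. Those of (1.3) are analytic in $\psi_\tau$ and $\nabla\psi$. For a product of $b$ factors of orders $n_1,\dots,n_b$ with sum $n$, we have $n\le b\,n_1\cdots n_b$. This absorbs the factor $n$ in front of $\|G_n\|_1$, as well as the gradient in $\nabla|T|^2$.

By Step 1 and (3.3), the formal series $\mathsf M(\xi)=\sum M_n\xi^n$ is therefore dominated, coefficient by coefficient, by
$$
M_1\xi+\frac{K'\mathsf M^2}{1-K'\mathsf M}
$$
for some constant $K'$. The equation obtained by replacing domination with equality has an analytic solution vanishing at $\xi=0$. Hence $M_n\le K_1^n$ for some $K_1$.

It follows that each derivative of $X_n$ in $(\tau,\omega)$, and its first derivative in $y$, is bounded on $\overline{\mathcal O}$ by a power of $n$ times
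$$
\big(K_1e^{\sigma_1\tau}(1+|\tau|)^{2J}\big)^n .
$$
The series thus converges for $\tau\le\tau_0$ if $\tau_0$ is negative enough, and its sum solves (1.2)–(1.3). Higher derivatives in $y$ are controlled by Cauchy's estimates inside $(0,y_1)$. Near the two endpoints, which are not characteristic, they are controlled by the equation. The terms with $n\ge2$ add up to $O(e^{3\sigma_1\tau/2})$. ∎

**Theorem 3.3.** *Let $d\in\{2,3\}$ and $1<\gamma\le5/3$. Every Guderley profile is nonlinearly unstable in the sense of Definition 1.3, with axisymmetric perturbations and with $\tau_\varepsilon=O(|\ln\varepsilon|)$ for each fixed $m$.*

*For $\gamma$ close to $1$, the perturbed shocks can moreover be chosen so that the front at time $\tau_\varepsilon$ is, up to scale, a fixed surface that is not a sphere.*

*Proof.* Apply Proposition 3.2 to the solution given by Theorem 2.5, with $\sigma_1=1$ in the second case of that theorem. By (1.6), the values of $\ln\mathsf p$ at the two poles of the front differ by $ce^{\sigma_1\tau}(1+o(1))$ as $\tau\to-\infty$. Here $c=4(1-\sigma_1)$ or $c=-4$, so $c\neq0$. We may therefore fix $\tau_0$ with $\mathcal Q_0:=\mathcal Q(\tau_0)>1$.

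In each $C^m$ norm, the perturbation is $O(e^{\sigma_1\tau/2})$ as $\tau\to-\infty$. System (1.2)–(1.3) is autonomous in $\tau$. Translating the interval $[\tau_0-\tau_\varepsilon,\tau_0]$ to $[0,\tau_\varepsilon]$, with $\tau_\varepsilon$ a large multiple of $|\ln\varepsilon|$, gives the first claim.

For $\gamma$ close to $1$, use instead the eigenvalue $\sigma_1\in(0,1/2)$ of degree two given by Theorem 2.6. The same argument applies to the pressure, comparing a pole with the equator, and $\psi=e^{\sigma_1\tau}(Z_2+o(1))$. For a sphere, $\psi$ would agree up to quadratic terms with a combination of harmonics of degree at most one. So the front at $\tau_0$ is not a sphere once $\tau_0$ is negative enough. ∎
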